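\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mtheo}{Theorem}
\renewcommand{\themtheo}{\Alph{mtheo}}
\theoremstyle{definition}
\newtheorem*{conjecture}{Conjecture}
\numberwithin{equation}{section}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\conv}{conv}
\def\bR{\mathbb{R}}
\def\bC{\mathbb{C}}
\def\bZ{\mathbb{Z}}
\def\cA{\mathcal{A}}
\def\cC{\mathcal{C}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}
\def\cU{\mathcal{U}}
\def\cZ{\mathcal{Z}}
\def\sW{\mathscr{W}}
\def\sH{\mathsf{H}}
\def\u{{\rm u}}
\def\dH{\dim_{\rm H}}

\begin{document}

\title[Non-conformal behavior of geodesic flows]{Non-conformal behavior of geodesic flows\\ of pinched manifolds}
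\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the Hausdorff dimension of the Lyapunov level sets, throughout the relative interior of the spectrum, for the geodesic flow of every closed manifold with strictly $1/2$-pinched negative curvature. In odd dimension other than $7$, strict $1/4$-pinching suffices. No genericity is assumed. We also prove that every Gibbs measure has the dimension predicted by its entropy and exponents, and that its Lyapunov spectrum is simple unless the curvature is constant.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a closed connected smooth Riemannian manifold of dimension $m+1\ge3$ and negative sectional curvature, and let $G=(g^t)_{t\in\bR}$ be its geodesic flow on $T^1M$. Given $\alpha=(\alpha_1,\ldots,\alpha_m)$ with $\alpha_1\ge\ldots\ge\alpha_m>0$, put
\[
 \cL^+(\alpha)=\{v\in T^1M\colon v\text{ is forward regular with exponents }0,\pm\alpha_1,\ldots,\pm\alpha_m\}.
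\]
This means that the logarithms of the singular values of $dg^t_v$, divided by $t$, converge to these numbers as $t\to\infty$. Define $\cL^-(\alpha)$ with $g^{-t}$ in place of $g^t$, and let $\cL(\alpha)=\cL^-(\alpha)\cap\cL^+(\alpha)$.

For an ergodic measure $\mu$ let $h(\mu)$ be its entropy and $\lambda(\mu)=(\lambda_1\ge\ldots\ge\lambda_m)$ its positive exponents. Let $\cA\subset\bR^m$ be the closure of the set of all $\lambda(\mu)$. The pressure and its Legendre transform are
\[
 P(q)=\sup_{\mu\text{ ergodic}}\big(h(\mu)+q\cdot\lambda(\mu)\big),\qquad
 \cE(\alpha)=\inf_{q\in\bR^m}\big(P(q)-q\cdot\alpha\big),
\]
and the \emph{Lyapunov dimension} is
\begin{equation}\label{eq:D}
 D(h,\alpha)=\min_{1\le k\le m}\Big(\frac{h}{\alpha_k}+\sum_{j>k}\Big(1-\frac{\alpha_j}{\alpha_k}\Big)\Big).
\end{equation}
Throughout the paper we assume the following, after rescaling the metric.

\smallskip
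\noindent\textbf{Hypothesis (P).} The sectional curvature takes values in $[-b^2,-1]$, where either $b^2<2$, or $b^2<4$ and $\dim M$ is odd and different from $7$.

\begin{mtheo}\label{thm:A}
Assume {\rm(P)}. The set $\cA$ is convex. For every $\alpha$ in its relative interior we have $\cE(\alpha)=\sup\{h(\mu)\colon\mu\text{ ergodic},\ \lambda(\mu)=\alpha\}$ and
\[
 \dH\cL(\alpha)=1+2D(\cE(\alpha),\alpha).
\]
Moreover, $\dH(\cL^+(\alpha)\cap\sW^\u_\varepsilon(v))=D(\cE(\alpha),\alpha)$ for every local unstable manifold $\sW^\u_\varepsilon(v)$, and likewise for $\cL^-(\alpha)$ and local stable manifolds.
\end{mtheo}

A \emph{Gibbs measure} is the equilibrium measure of a H\"older continuous potential. The Liouville measure and the measure of maximal entropy are examples.

\begin{mtheo}\label{thm:B}
Assume {\rm(P)} and let $\mu$ be a Gibbs measure.
\begin{enumerate}
\item Either the curvature is constant or $\lambda_1(\mu)>\ldots>\lambda_m(\mu)$.
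\item The measure $\mu$ is exact dimensional, of dimension $1+2D(h(\mu),\lambda(\mu))$.
\end{enumerate}
\end{mtheo}

For surfaces one has $D(h,\alpha)=h/\alpha$, and the formula of Theorem~\ref{thm:A} goes back to the work of Pesin and Sadovskaya \cite{PS} on conformal hyperbolic flows. Burns and Gelfert \cite{BuG} and Gelfert \cite{Gel} studied the level sets on rank $1$ surfaces. It is pointed out in \cite{Gel} that these methods give no dimension formula on manifolds of higher dimension, not even for Anosov flows. The difficulty is that the flow is no longer conformal; see the survey \cite{BaG}. The quantity \eqref{eq:D}, which stems from Kaplan and Yorke \cite{KY} and Falconer \cite{Fal}, is then a natural upper bound. But the dimension drops if small pieces of the set line up along a strongly expanded direction.

Such a drop has been excluded under explicit hypotheses in low dimensions: for planar self-affine sets by B\'ar\'any, Hochman, and Rapaport \cite{BHR}, with the multifractal analysis in \cite{BJKR}; for self-affine measures in $\bR^3$ by Rapaport \cite{Rap}; for stationary measures on the projective plane by Li, Pan, and Xu \cite{LPX}; and, closest to our setting, for non-linear surface repellers by Li, Pan, Tong, and Xu \cite{LPTX}. These results assume irreducibility or non-integrability. Here the dimension is arbitrary, and the irreducibility is \emph{deduced} from the geometry for every metric satisfying (P). The entropy spectrum of typical fiber-bunched cocycles was studied by Mohammadpour \cite{Moh}.

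Concerning Theorem~\ref{thm:B}(1), Butler \cite{But} proved under strict $1/4$-pinching that the curvature is constant if \emph{all} positive exponents of $\mu$ coincide. Mitsutani \cite{Mit}, using the criterion of Bonatti and Viana \cite{BV}, obtained simplicity for an open and dense set of such metrics. Under (P), a \emph{single} coincidence already forces constant curvature. Some pinching is needed for this, as complex hyperbolic manifolds show.

The proof has three steps. First, the fundamental group acts on the sphere at infinity, and we show that its derivatives are Zariski dense. For odd $\dim M\ne7$ this rests on the topological obstruction used by Brin and Gromov \cite{BrG} for frame flows. In general it comes from a tangency argument for the transition between two affine charts of the sphere. Second, at most small scales a measure is close to a product in the Oseledets coordinates. Two pasts with a common future give two such coordinate systems which differ by a shear, and Hochman's inverse theorem \cite{Hoc} then excludes a dimension drop. This step is inspired by the product lemma of Einsiedler and Katok \cite{EK}, by local entropy averages \cite{HS}, and by \cite{BHR}; compare also Wu's projection theorem \cite{Wu}. Third, we realize each interior $\alpha$ on a horseshoe, in the spirit of \cite{AMS,MoS}.

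Our methods have two limitations. They need the pinching, and they give only the upper bound at the relative boundary of $\cA$. We expect that neither restriction is necessary for the formula.

\begin{conjecture}
For every closed manifold of negative curvature and every $\alpha\in\cA$ we have $\dH\cL(\alpha)=1+2D(\cE(\alpha),\alpha)$.
\end{conjecture}

Section~\ref{s:lev} transfers the level sets to the sphere at infinity and proves the upper bound. Section~\ref{s:pre} collects the tools from ergodic theory. Zariski density and simplicity are proved in Section~\ref{s:zar}. Section~\ref{s:twi} contains the dimension argument and the proof of Theorem~\ref{thm:B}, and Section~\ref{s:proof} the proof of Theorem~\ref{thm:A}.

\section{Characterization of level sets}\label{s:lev}

Let $\widetilde M$ be the universal cover, $\Gamma$ its deck group, and $S$ its sphere at infinity. Write $v^-,v^+\in S$ for the endpoints of the geodesic of $v\in T^1\widetilde M$. We use the same notation for subsets of $T^1M$ and their lifts. The aim of this section is the following statement, in which $\cE^*$ is the growth rate defined in \eqref{eq:Estar}.

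\begin{proposition}\label{p:upper}
There is a $\Gamma$-invariant set $L(\alpha)\subset S$ such that $\cL^\pm(\alpha)=\{v\colon v^\pm\in L(\alpha)\}$. If it is nonempty, its packing dimension is at most $D(\cE^*(\alpha),\alpha)$.
\end{proposition}

\subsection{Geometry}

Let $E^\u_v$ be the tangent space of the strong unstable leaf $\sW^\u(v)$, with the norm given by its projection to $TM$. By comparison,
\begin{equation}\label{eq:rates}
 e^t\|u\|\le\|dg^tu\|\le e^{bt}\|u\|\qquad(u\in E^\u,\ t\ge0).
\end{equation}
The stable and unstable bundles are $C^{1+\beta}$ for all $0<\beta<2/b-1$, see \cite{HP,Has}. Fix such a $\beta$. If $b^2<2$ we can and do take $\beta>b-1$.

As the space of weak stable leaves, $S$ is therefore a $C^{1+\beta}$ manifold diffeomorphic to the $m$-sphere, on which $\Gamma$ acts minimally by $C^{1+\beta}$ diffeomorphisms. We fix a continuous Riemannian metric on $S$. The map $w\mapsto w^+$ identifies $\sW^\u(v)$ with $S\setminus\{v^-\}$ and $E^\u_v$ with $T_{v^+}S$. The map $v\mapsto(v^-,v^+)$ is a $C^1$ submersion whose fibers are the orbits. We write points of $T^1\widetilde M$ as $(\eta,\xi,t)$, where $\eta=v^-$, $\xi=v^+$, and $t$ is the Busemann parameter based at $\eta$.

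\subsection{Affine charts}

\begin{lemma}\label{l:charts}
There is a $\Gamma$-equivariant family of $C^{1+\beta}$ diffeomorphisms $\phi_v\colon S\setminus\{v^-\}\to E^\u_v$, continuous in $v$ in the $C^1$ topology on compact sets, such that $\phi_v(v^+)=0$, $d\phi_v(v^+)={\rm id}$, and $\phi_{g^tv}=dg^t\circ\phi_v$. If $v^-=w^-$, then $\phi_w\circ\phi_v^{-1}$ is affine.
\end{lemma}

\begin{proof}
By \eqref{eq:rates}, $\|dg^{-n}|_{E^\u}\|^2\,\|dg^n|_{E^\u}\|\le e^{(b-2)n}$, and $b<2$. Under this condition \cite[Proposition 4.1]{Sad} gives smooth diffeomorphisms $\sW^\u(v)\to E^\u_v$, tangent to the identity at $v$ and depending continuously on $v$ in the $C^\infty$ topology, which conjugate $g^1$ to its derivative. These are the $\phi_v$. For $w\in\sW^\u(v)$ we have
\[
 \phi_w\phi_v^{-1}=dg^n\circ(\phi_{g^{-n}w}\phi_{g^{-n}v}^{-1})\circ dg^{-n}.
\]
So the second derivative of this map is $O(e^{(b-2)n})$ for every $n$, and hence zero. The same estimate shows that $dg^{-t}\phi_{g^tv}\phi_v^{-1}$ is affine, and therefore the identity.
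\end{proof}

A \emph{chart with pole $\eta$} is a map $\phi_v$ with $v^-=\eta$, followed by an affine isomorphism onto $\bR^m$. If $\phi$ is such a chart, then $\phi\circ\gamma$ is a chart with pole $\gamma^{-1}\eta$. An object on $S\setminus\{\eta\}$, or on an unstable leaf, is \emph{parallel} if it is constant in these charts.

\subsection{Singular values}

Fix $o\in\widetilde M$ and $R>\diam M$. For $\gamma\in\Gamma\setminus\{{\rm id}\}$ let $|\gamma|$ be the distance from $o$ to $\gamma o$, let $v_\gamma$ be the unit vector at $o$ pointing to $\gamma o$, and put $w_\gamma=\gamma^{-1}g^{|\gamma|}v_\gamma$. Let $\kappa(\gamma)=(\kappa_1\ge\ldots\ge\kappa_m)$ be the logarithms of the singular values of $dg^{|\gamma|}$ on $E^\u_{v_\gamma}$. By Lemma~\ref{l:charts},
\begin{equation}\label{eq:cartan}
 \gamma=\varphi_\gamma^{-1}\circ\diag(e^{-\kappa_1(\gamma)},\ldots,e^{-\kappa_m(\gamma)})\circ\psi_\gamma,
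\end{equation}
where $\varphi_\gamma$ and $\psi_\gamma$ are $\phi_{v_\gamma}$ and $\phi_{w_\gamma}$ followed by linear isometries. Since $v_\gamma$ and $w_\gamma$ are based at $o$, these charts range in a compact family. In analogy with Quint's growth indicator \cite{Qui}, put
\begin{equation}\label{eq:Estar}
 \cE^*(\alpha)=\lim_{\varepsilon\to0}\limsup_{t\to\infty}\frac1t\log\#\big\{\gamma\colon\big||\gamma|-t\big|\le2R,\ |\kappa(\gamma)-t\alpha|\le\varepsilon t\big\}.
\end{equation}

Say that $(v,t)$ \emph{follows} $\gamma$ if $v$ and $\gamma^{-1}g^tv$ are based within distance $R$ of $o$. In this case $dg^t|_{E^\u_v}$ is the inverse of $d\gamma(\gamma^{-1}v^+)$, up to uniformly bounded identifications. For large $t$, thinness of triangles keeps $\gamma^{-1}v^+$ at a definite distance from the pole $w_\gamma^-$ of $\psi_\gamma$. So \eqref{eq:cartan} shows that the logarithms of the singular values of $dg^t|_{E^\u_v}$ are $\kappa(\gamma)+O(1)$, and that
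\begin{equation}\label{eq:box}
 \varphi_\gamma(v^+)\in\prod_j\big[-Ce^{-\kappa_j(\gamma)},Ce^{-\kappa_j(\gamma)}\big].
\end{equation}
By convexity of the distance function, the orbit segments following one $\gamma$ lie in boundedly many Bowen balls of any given radius. Katok's entropy formula \cite{Kat} therefore gives
\begin{equation}\label{eq:hE}
 h(\mu)\le\cE^*(\lambda(\mu))\quad\text{for every ergodic }\mu.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{p:upper}]
The stable cocycle is symplectically dual to the unstable one. Hence $v\in\cL^+(\alpha)$ if and only if the singular values of $dg^t|_{E^\u_v}$ grow at the rates $\alpha_j$. This condition depends only on $v^+$, and it defines $L(\alpha)$. Also, $\cL^-(\alpha)=-\cL^+(\alpha)$.

Fix $k$ and $\varepsilon>0$. If $v$ is based at $o$ and $v^+\in L(\alpha)$, then for all large $t$ the pair $(v,t)$ follows one of the elements counted in \eqref{eq:Estar}. For such an element, the box \eqref{eq:box} is covered by $Ce^{m\varepsilon t}\prod_{j>k}e^{(\alpha_k-\alpha_j)t}$ balls of radius $e^{-\alpha_kt}$. Thus $L(\alpha)$ is a countable union of sets whose upper box dimension is at most the $k$th term of \eqref{eq:D} for $h=\cE^*(\alpha)$, up to an error which tends to $0$ with $\varepsilon$.
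\end{proof}

\section{Some ergodic preliminaries}\label{s:pre}

Write $\widetilde\mu$ for the lift of an invariant measure $\mu$. If $\mu$ is Gibbs, then $\widetilde\mu$ is equivalent to $\nu^-\times\nu^+\times{\rm Leb}$, where $\nu^\pm$ are non-atomic $\Gamma$-quasi-invariant probability measures on $S$, see \cite{PPS}.

Let $\mu$ be ergodic. The Oseledets splitting of $E^\u_v$ defines two filtrations. The \emph{slow} one consists of the sums of the spaces with exponent at most a given number. It is determined by forward growth rates, so as a filtration of $T_{v^+}S$ it depends only on $v^+$. The \emph{fast} one, defined by the opposite inequality, is determined by backward growth rates. By Lemma~\ref{l:charts} it is parallel along unstable leaves and depends only on $v^-$. We will use the following invariance principle.

\begin{theorem}[Ledrappier \cite{Led}; see also {\cite[Theorem B]{AV}}]\label{t:inv}
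Let $f$ be an automorphism of a Lebesgue probability space, and let $\mathcal B\supset f^{-1}\mathcal B$ be a $\sigma$-algebra whose iterates generate. Consider a $\mathcal B$-measurable linear cocycle which is bounded, has bounded inverse, and has a single Lyapunov exponent. If a probability measure is invariant under the projectivized cocycle and projects to the given measure, then its fiber measures are $\mathcal B$-measurable.
\end{theorem}

Suppose now that $\lambda_1(\mu)>\ldots>\lambda_m(\mu)$, and let $E^1_v\subset\ldots\subset E^m_v$ be the fast flag, with $E^0_v=0$. The corresponding Pesin unstable manifolds are the affine subspaces $\phi_v^{-1}(E^j_v)$. Choose $t_0>0$ such that $f=g^{t_0}$ is ergodic. Choose a measurable partition $\zeta$ subordinate to $\sW^\u$, with atoms of uniformly bounded diameter, which is refined by $f^{-1}\zeta$. Let $\zeta^j$ be the partition with atoms $\zeta(v)\cap\phi_v^{-1}(E_v^j)$, and let $\mu_v^j$ be its conditional measures.

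\begin{theorem}[Ledrappier and Young {\cite[Theorem C and Section 11]{LY}}]\label{t:LY}
There are $\delta_1,\ldots,\delta_m\in[0,1]$ with $h(\mu)=\sum_j\delta_j\lambda_j(\mu)$ such that, for almost every $v$, the measure $\mu^m_v$ is exact dimensional of dimension $\delta=\sum_j\delta_j$, and the image of $\mu_v^j$ under $\phi_v$ and the projection to $E^j_v/E^{j-1}_v$ has lower pointwise dimension at least $\delta_j$ at the origin.
\end{theorem}

Finally, let $\rho$ be a probability measure on $\bR$. Write $H_q(\rho)$ for its entropy, in base $2$, with respect to the dyadic intervals of length $2^{-q}$. A \emph{component of level $r$} is the conditional measure on a $\rho$-random dyadic interval of length $2^{-r}$, rescaled to $[0,1)$. If $\rho$ lives on $[0,1]$, the chain rule gives
\begin{equation}\label{eq:multi}
 H_q(\rho)=\frac1p\sum_{r=1}^q\mathbb E\,H_p(\text{component of level }r)+O(p).
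\end{equation}

\begin{theorem}[Hochman {\cite[Theorem 2.7]{Hoc}}]\label{t:hoc}
Given $\varepsilon>0$ and $p\ge1$ there is $c>0$ such that the following holds for all large $q$. If $\rho,\rho'$ are probability measures on $[0,1]$ and $H_q(\rho*\rho')<H_q(\rho)+cq$, then there are disjoint sets $I,J\subset\{1,\ldots,q\}$ with $\#(I\cup J)>(1-\varepsilon)q$ such that:
\begin{itemize}
\item for $r\in I$, a component of $\rho$ of level $r$ has $H_p>(1-\varepsilon)p$ with probability greater than $1-\varepsilon$;
\item for $r\in J$, a component of $\rho'$ of level $r$ has $H_p<\varepsilon p$ with probability greater than $1-\varepsilon$.
\end{itemize}
\end{theorem}

\section{Invariant structures on the sphere at infinity}\label{s:zar}

\subsection{Zariski density}

\begin{proposition}\label{p:zar}
Suppose that the curvature is not constant. Let $\phi$ be a chart with pole $\eta$, and let $\xi\in S$. Then no nonzero homogeneous polynomial on $\Hom(T_\xi S,\bR^m)$ vanishes on all the maps $d(\phi\circ\gamma)(\xi)$ with $\gamma\in\Gamma$ and $\gamma\xi\ne\eta$.
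\end{proposition}

\begin{lemma}\label{l:group}
Let $\sH\subset GL(m,\bR)$ be an algebraic subgroup containing the scalars. Suppose that the structure group of $TS$ has a $\Gamma$-invariant $\beta$-H\"older reduction to $\sH$. Then either $\sH\supset SL(m,\bR)$ or the curvature is constant.
\end{lemma}

\begin{proof}
Let $\sH^0$ be the identity component and $\mathfrak h$ the Lie algebra. It suffices to show that either $\mathfrak h\supset\mathfrak{sl}(m,\bR)$ or, for some inner product, $\mathfrak h\subset\bR\oplus\mathfrak{so}(m)$. Indeed, in the second case $\sH$ is compact modulo scalars, so $dg^t|_{E^\u}$ is uniformly quasiconformal. In dimension at least three this implies constant curvature by Yue's theorem \cite{Yue}; see also \cite{But}. Let $\Sym_0$ be the space of traceless symmetric matrices, and recall that it generates $\mathfrak{sl}(m,\bR)$.

\smallskip\noindent\textbf{The case of even $m\ne6$.}
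Since $S$ is simply connected, the structure group reduces to $\sH^0$ and then to a maximal compact subgroup $K\subset\sH^0$. We may assume $K\subset SO(m)$. For these $m$, the tangent bundle of the sphere has no reduction to a proper closed connected subgroup of $SO(m)$, by Leonard \cite[Theorem I]{Leo}. Thus $\mathfrak h=\bR\oplus\mathfrak{so}(m)\oplus(\mathfrak h\cap\Sym_0)$. As $\Sym_0$ is irreducible under $SO(m)$, the claim follows.

In the remaining cases $b^2<2$, so that $\beta>b-1$.

\smallskip\noindent\textbf{The reduction is parallel.}
It defines a flow-invariant $\beta$-H\"older $\sH$-structure on $E^\u\to T^1M$. Let $w\in\sW^\u(v)$. The points $g^{-t}v$ and $g^{-t}w$ are at distance $O(e^{-t})$. So the structure at $g^{-t}w$ is obtained from the parallel translate of the structure at $g^{-t}v$ by a linear map ${\rm id}+O(e^{-\beta t})$. Conjugate by $dg^t$. By \eqref{eq:rates}, the same holds at $w$ and $v$ with a map ${\rm id}+O(e^{(b-1-\beta)t})$. Letting $t\to\infty$ shows that the structure is parallel.

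\smallskip\noindent\textbf{The group is transitive on hyperplanes.}
Take charts $\phi,\phi'$ with distinct poles $\eta,\eta'$ and with $\phi(\eta')=0=\phi'(\eta)$. The transition map $\Psi=\phi'\circ\phi^{-1}$ is a $C^1$ diffeomorphism of $\bR^m\setminus\{0\}$ which exchanges $0$ and $\infty$. Since the structure is parallel in both charts, we can normalize them so that $d\Psi(x)\in\sH^0$ for all $x$.

Let $\ell,\ell'$ be nonzero linear forms. The set $Y=\{\ell\circ\Psi=1\}$ is a nonempty $C^1$ hypersurface, and $Y\cup\{0\}$ is compact. Either $\ell'$ vanishes on $Y$, or it has a nonzero extremum on $Y\cup\{0\}$. In both cases $\ell'|_Y$ has a critical point $x\in Y$. At this point $\ell\circ d\Psi(x)$ is proportional to $\ell'$. Hence $\sH^0$ is transitive on hyperplanes.

\smallskip\noindent\textbf{Conclusion.}
In particular $\sH$ is irreducible, hence reductive, and so self-adjoint for a suitable inner product \cite{Mos}. Write $\mathfrak h=\bR\oplus\mathfrak k\oplus\mathfrak p$ with $\mathfrak k\subset\mathfrak{so}(m)$ and $\mathfrak p\subset\Sym_0$. In the Iwasawa decomposition $\sH^0=KAN$, the triangular group $AN$ fixes a hyperplane. So $K$ is transitive on hyperplanes, and hence on the unit sphere of $\bR^m$. By the classification of such groups \cite{MS,Bor}, for odd $m$ we have $K=SO(m)$, or $m=7$ and $K=G_2$. For $m=6$ we have $K=SO(6)$, $U(3)$, or $SU(3)$.

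The space $\mathfrak p$ is $K$-invariant, and $\Sym_0$ is irreducible under $SO(m)$ and $G_2$. Under $SU(3)$ and $U(3)$ it is the sum of two inequivalent irreducible spaces, the complex linear and the antilinear maps. It only remains to exclude that $\mathfrak p$ is one of these two.

In the first case $\sH^0\subset GL(3,\bC)$. Then $\Psi$ is holomorphic on $\bC^3\setminus\{0\}$ and extends over $0$ by Hartogs' theorem, which is absurd. In the second case $\mathfrak h\subset\bR\oplus\mathfrak{sp}(6,\bR)$. Then $\Psi^*\varpi=u\varpi$ for the standard symplectic form $\varpi$ and a continuous function $u$. This form is closed in the sense of distributions, so $du\wedge\varpi=0$ and $u$ is constant. Thus $\Psi$ has constant Jacobian. But it maps the punctured unit ball onto a set of infinite volume, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:zar}]
Fix a degree $n$. Let $U(\xi)\subset\Hom(T_\xi S,\bR^m)^{\otimes n}$ be the span of the tensors $d(\phi\circ\gamma)(\xi)^{\otimes n}$. The family $U$ is $\Gamma$-equivariant, and $\dim U(\xi)$ is lower semicontinuous. By minimality this dimension is constant. So $U$ is a vector bundle, locally spanned by $\beta$-H\"older sections.

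Choosing a frame of $T_\xi S$ turns $U(\xi)$ into a point of a Grassmannian on which $GL(m,\bR)$ acts algebraically. Its orbit $O(\xi)$ does not depend on the frame, and $O(\gamma\xi)=O(\xi)$. By minimality and continuity, $O(\xi')\subset\overline{O(\xi)}$ for all $\xi,\xi'$. Orbits of algebraic actions are locally closed, so all the $O(\xi)$ coincide.

The frames in which $U$ equals a fixed point of this orbit thus form a $\Gamma$-invariant $\beta$-H\"older reduction to its stabilizer. By Lemma~\ref{l:group}, $U(\xi)$ is invariant under $SL(T_\xi S)$. A homogeneous polynomial of degree $n$ which vanishes on our maps is a linear form vanishing on $U(\xi)$. It therefore vanishes on the $SL(T_\xi S)$-orbit of an isomorphism and on its multiples. This is an open set, so the polynomial is zero.
\end{proof}

\subsection{Simplicity of the spectrum}

The next argument adapts the idea of Gol'dsheid and Margulis \cite{GM} that Zariski density implies simplicity.

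\begin{proposition}\label{p:simple}
If the curvature is not constant, then every Gibbs measure $\mu$ satisfies $\lambda_1(\mu)>\ldots>\lambda_m(\mu)$.
\end{proposition}

\begin{proof}
Suppose that an Oseledets space $B_v\subset E^\u_v$ has dimension at least two. There are consecutive members $E^-\subset E^+$ of the fast filtration and $F^-\subset F^+$ of the slow filtration such that $B=E^+\cap F^+$ projects isomorphically onto $E^+/E^-$ and onto $F^+/F^-$.

Take a flow-invariant probability measure on the projectivization of $B$ which projects to $\mu$, and let $\mathsf m_v$ be its fiber measures. The bundle $F^+/F^-$ is constant along stable leaves. Apply Theorem~\ref{t:inv} to $g^1$ and a partition subordinate to these leaves. It shows that $\mathsf m_v$, viewed in $F^+/F^-$, is almost everywhere an equivariant function $\mathsf m^+(v^+)$. Applied to $g^{-1}$, it shows that $\mathsf m_v$, viewed in $E^+/E^-$, is almost everywhere a parallel family $\mathsf m^-(v^-)$.

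By quasi-invariance we can choose $\eta,\xi$ such that these statements hold at all the pairs $(\eta,\gamma\xi)$. Let $\phi$ be a chart with pole $\eta$, and regard $E^\pm(\eta)$ as subspaces of $\bR^m$. For $A\in\Hom(T_\xi S,\bR^m)$ in general position, the space $E^+(\eta)\cap AF^+(\xi)$ is the graph of an isomorphism
\[
 \mathsf s(A)\colon F^+(\xi)/F^-(\xi)\to E^+(\eta)/E^-(\eta).
\]
The map $\mathsf s$ is rational and homogeneous, and it takes every isomorphism as a value. For each $A=d(\phi\circ\gamma)(\xi)$, the map $\mathsf s(A)$ is defined and carries $\mathsf m^+(\xi)$ to $\mathsf m^-(\eta)$. By Proposition~\ref{p:zar}, the cone of isomorphisms with this property is Zariski dense. Hence so is the stabilizer of $\mathsf m^+(\xi)$. But by Furstenberg's lemma \cite{Fur}, the stabilizer of a probability measure on a projective space is compact modulo scalars or preserves a finite union of proper nonzero subspaces. In dimension at least two, no such group is Zariski dense.
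\end{proof}

\section{Dimension of twisted measures}\label{s:twi}

Let $\mu$ be ergodic with simple spectrum. If $(\eta,\xi)$ is Oseledets regular, then $T_\xi S$ has an Oseledets basis $e_1,\ldots,e_m$, with $e_j$ belonging to $\lambda_j$. If $(\eta',\xi)$ is regular too, the two bases define the same slow flag. So the matrix $T$ which converts coordinates in the first basis into coordinates in the second is lower triangular. We call $(\eta,\eta',\xi)$ \emph{twisted} if $T_{j,j-1}\ne0$ for $j=2,\ldots,m$.

We call $\mu$ \emph{twisted} if there are probability measures $\nu^\pm$ on $S$ with the following properties:
\begin{itemize}
\item $\nu^-\times\nu^+\times{\rm Leb}$ is absolutely continuous with respect to $\widetilde\mu$;
\item every set of full $\nu^-$-measure contains points $\eta,\eta'$ such that $(\eta,\eta',\xi)$ is twisted for a set of $\xi$ of positive $\nu^+$-measure.
\end{itemize}

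\begin{proposition}\label{p:dim}
If $\mu$ is twisted, then $\nu^+$ is exact dimensional, of dimension $D(h(\mu),\lambda(\mu))$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Item (1) is Proposition~\ref{p:simple}. In constant curvature, item (2) is the classical conformal formula \cite{LY,PS}. Suppose that the curvature is not constant. We show that $\mu$ is twisted.

Given a set of full $\nu^-$-measure, choose a typical $\eta$ whose whole $\Gamma$-orbit lies in it. Let $\phi$ be a chart with pole $\eta$ in which the fast flag is $\langle e_1\rangle\subset\langle e_1,e_2\rangle\subset\ldots$, for the standard basis. For typical $\xi$, let $A_\gamma$ be the matrix of $d(\phi\circ\gamma)(\xi)$ in the Oseledets basis of $(\eta,\xi)$. Factor $A_\gamma=T^+T^-$ with $T^+$ upper triangular and $T^-$ lower triangular and unipotent. Up to scaling of the basis, $T^-$ is the matrix $T$ of the triple $(\eta,\gamma^{-1}\eta,\xi)$. The matrices with such a factorization and with all $T^-_{j,j-1}\ne0$ form a nonempty Zariski open cone. By Proposition~\ref{p:zar} it contains some $A_\gamma$. As $\Gamma$ is countable, one $\gamma$ works for a set of $\xi$ of positive measure.

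Proposition~\ref{p:dim} now gives the dimension of $\nu^+$. The image of $\mu$ under $v\mapsto-v$ is a Gibbs measure with the same entropy and exponents, so $\nu^-$ has the same dimension. Item (2) follows from the product structure.
\end{proof}

The rest of this section proves Proposition~\ref{p:dim}. For almost every unstable leaf, $\nu^+$ is absolutely continuous with respect to the conditional measures of $\mu$. So it is exact dimensional of dimension $\delta=\sum_i\delta_i$. For each $k$,
\[
 \delta=\frac{h(\mu)}{\lambda_k}+\sum_i\delta_i\Big(1-\frac{\lambda_i}{\lambda_k}\Big).
\]
This is at most the $k$th term in \eqref{eq:D}, with equality if $\delta_i=0$ for $i<k$ and $\delta_i=1$ for $i>k$. It therefore suffices to show, for each $j\ge2$, that
\begin{equation}\label{eq:goal}
 \delta_j<1\quad\Longrightarrow\quad\delta_{j-1}=0.
\end{equation}

\subsection{Two systems of coordinates}

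Fix $j$. Choose $\eta,\eta'$ as in the definition, and unstable leaves with these backward endpoints, such that $\nu^+$ is absolutely continuous with respect to the conditional measures on both. We also require that $\nu^+$-almost every point be $\mu$-typical on both leaves. By Lusin's theorem there is a compact set $X\subset S\setminus\{\eta,\eta'\}$ of positive measure on which the triple is twisted and both Oseledets bases are continuous. We may assume that $X$ lies in one atom of $\zeta$ on each leaf.

Let $\xi_*$ be in the support of $\nu^+|_X$. Choose charts $x=(x_1,\ldots,x_m)$ and $x'$, with poles $\eta$ and $\eta'$, in which the respective Oseledets bases at $\xi_*$ are the standard basis. The derivative $T$ of $x'\circ x^{-1}$ at $x(\xi_*)$ is lower triangular. After rescaling the bases, $T_{jj}=T_{j,j-1}=1$.

For $Q\ge1$ let $\nu_Q$ be the normalized restriction of $\nu^+$ to the intersection of $X$ with a ball about $\xi_*$. We take the radius less than $1/Q$, and so small that in each chart the Oseledets basis stays within $2^{-Q}$ of the standard one. Constants $C$ below do not depend on $Q$, nor on the scales $s$ and $q$.

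Let $\cD^i_s$ be the partition given by the dyadic intervals of length $2^{-s}$ in the coordinate $x_i$. Put $\cD_s=\bigvee_i\cD^i_s$ and $\cD_s^{\ne i}=\bigvee_{k\ne i}\cD^k_s$. The next two lemmas hold equally for the corresponding partitions $\cD'$ defined by $x'$.

\begin{lemma}\label{l:piece}
For every $\varepsilon>0$ there is $q_0$ with the following property. Let $q\ge q_0$ and $Q\ge1$. Let $\cG_s$, $s\ge1$, be partitions coarser than $\cC_s=\cD^i_s\vee\cD^{\ne i}_{s+Q}$. Then
\[
 \limsup_{N\to\infty}\frac1N\sum_{s=1}^N\nu_Q\Big\{\xi\colon\nu_Q\big(\cD^i_{s+q}(\xi)\,\big|\,\cG_s(\xi)\big)>2^{-q(\delta_i-\varepsilon)}\Big\}\le\varepsilon.
\]
\end{lemma}

\begin{proof}
Identify $S\setminus\{\eta\}$ with the chosen leaf. Let $\mu^\u$ be the conditional measure of $\mu$ on the atom of $\zeta$ containing $X$.

Let $J_n(v)$ be the expansion of $df^n$ from the line $E^i/E^{i-1}$ in the chart $x$ to the line $E^i_{f^nv}/E^{i-1}_{f^nv}$. By \eqref{eq:rates}, $J_{n+1}/J_n\in[e^{t_0},e^{bt_0}]$. Since $f^n$ is affine in charts, $J_n$ varies by a bounded factor on each atom of $f^{-n}\zeta^i$. Let $n(v,s)$ be the first $n$ for which the average of $J_n$ over the atom $(f^{-n}\zeta^i)(v)$ is at least $2^s$. This is a stopping time, so these atoms form a partition $\cZ_s$. The partitions $\cZ_s$ increase to the partition into points. Moreover, $J_{n(v,s)}(v)$ is comparable to $2^s$. So $n(v,s)\le Cs$, and each value $n$ occurs for at most $C$ values of $s$.

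Let $v\in X$ be typical and $s$ large, and put $n=n(v,s)$. The set $f^n\cZ_s(v)$ has bounded diameter. By Oseledets' theorem and simplicity, each point of $\cZ_s(v)$ is therefore, in the chart $x$, of the form
\[
 x(v)+\sum_{k\le i}c_ke_k(v),\qquad|c_i|\le C2^{-s},\quad|c_k|\le2^{-s-Q}\ \ (k<i).
\]
The fast flag is the standard flag in this chart, and $e_i(v)$ is within $2^{-Q}$ of the standard vector. Hence, on $\cZ_s(v)$, the coordinates $x_k$ with $k>i$ are constant, $x_i$ varies by at most $C2^{-s}$, and the $x_k$ with $k<i$ vary by at most $C2^{-s-Q}$. Consequently
\begin{equation}\label{eq:few}
 \cZ_s(v)\text{ meets at most }C\text{ atoms of }\cC_s.
\end{equation}

Write $A=\cD^i_{s+q}(v)$ and fix a small $\varepsilon'>0$. We claim that each of the following inequalities fails with probability at most $\varepsilon'$, in the upper Ces\`aro mean over $s$, provided that $q$ is large:
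\begin{align}
 \mu^\u(A\mid\cZ_s(v))&\le C2^{-q(\delta_i-\varepsilon')},\label{eq:i}\\
 \nu_Q(A\mid\cZ_s(v))&\le2\mu^\u(A\mid\cZ_s(v)),\label{eq:ii}\\
 \nu_Q(\cC_s(v)\mid\cZ_s(v))&\ge\varepsilon'/C,\label{eq:iii}\\
 \nu_Q(A\mid\cG_s(v))&\le\nu_Q(A\mid(\cZ_s\vee\cC_s)(v))/\varepsilon'.\label{eq:iv}
\end{align}

The left side of \eqref{eq:i} is at most the mass which the projection of $\mu^i_{f^nv}$ to $E^i/E^{i-1}$ gives to the ball of radius $C2^{-q}$ about the origin. By Theorem~\ref{t:LY}, \eqref{eq:i} holds unless $f^nv$ lies in a set whose $\mu$-measure tends to $0$ as $q\to\infty$. By Birkhoff's theorem and the properties of $n(v,s)$, the upper density of the exceptional $s$ is at most $C$ times that measure. This bound does not depend on $Q$.

The ratio of the two conditional measures in \eqref{eq:ii} is the ratio of the conditional expectations of $d\nu_Q/d\mu^\u$ with respect to $\cZ_s\vee\cD^i_{s+q}$ and to $\cZ_s$. By martingale convergence it tends to $1$ in $\nu_Q$-probability as $s\to\infty$. Inequality \eqref{eq:iii} follows from \eqref{eq:few}. Finally, $\cZ_s\vee\cC_s$ refines $\cG_s$, so the ratio of the two conditional measures in \eqref{eq:iv} has expectation at most $1$. Markov's inequality gives \eqref{eq:iv}.

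Together the four inequalities yield $\nu_Q(A\mid\cG_s(v))\le C(\varepsilon')^{-2}2^{-q(\delta_i-\varepsilon')}$. Take $\varepsilon'=\varepsilon/4$ and $q$ large.
\end{proof}

\subsection{Product structure at small scales}

Fix a non-principal ultrafilter on the positive integers. For a bounded array $u(Q,s)$ put
\[
 \langle u\rangle=\lim_Q\lim_N\frac1N\sum_{s=1}^Nu(Q,s),
\]
both limits being taken along the ultrafilter. This mean is linear, positive, and invariant under shifts of $s$. For random quantities we first take the expectation with respect to $\nu_Q$. Entropies of partitions refer to $\nu_Q$ and are in base $2$.

\begin{lemma}\label{l:prod}
For all $i$ and $q$ we have $\langle H(\cD^i_{s+q}\mid\cD_s)\rangle=q\delta_i$ and $\langle H(\cD_{s+q}\mid\cD_s)\rangle=q\delta$.
\end{lemma}

\begin{proof}
The second identity holds because each $\nu_Q$ is exact dimensional of dimension $\delta$. For $r\ge0$ put $c_i(r)=\langle H(\cD^i_{s+1}\mid\cD^i_s\vee\cD^{\ne i}_{s+r})\rangle$. This is non-increasing in $r$. By the chain rule and shift invariance,
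\begin{equation}\label{eq:chain}
 \big\langle H(\cD^i_{s+q}\mid\cD^i_s\vee\cD^{\ne i}_{s+q+r})\big\rangle=c_i(r+1)+\ldots+c_i(r+q).
\end{equation}
By Lemma~\ref{l:piece} the left side is at least $q\delta_i-o(q)$ as $q\to\infty$. Hence $c_i(r)\ge\delta_i$ for every $r$. Now \eqref{eq:chain} with $r=0$ gives
\[
 \big\langle H(\cD^i_{s+q}\mid\cD_s\vee\cD^{\ne i}_{s+q})\big\rangle\ge q\delta_i\quad\text{for \emph{every} }q.
\]
Expand $H(\cD_{s+q}\mid\cD_s)$ by the chain rule, one coordinate at a time and starting with $i$. The term of the coordinate $k$ has mean at least $q\delta_k$, and the means add up to $q\delta$. So equality holds in each term.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:dim}]
Assume $\delta_j<1$. Let $\rho$ be the conditional measure of $\nu_Q$ on a random atom of $\cD_s$, rescaled to $[0,1)^m$, and let $\rho_1,\ldots,\rho_m$ be its marginals. By Lemma~\ref{l:prod},
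\begin{equation}\label{eq:marg}
 \langle H_q(\rho_i)\rangle=q\delta_i.
\end{equation}

\smallskip\noindent\textbf{No entropy is gained under convolution.}
Fix $q$ and discretize $\rho$ at scale $2^{-q}$. By Lemma~\ref{l:prod}, its relative entropy with respect to the product of its marginals has mean zero. By Pinsker's inequality, so has its total variation distance from that product.

For large $Q$, on an atom of $\cD_s$ and in the rescaled coordinates $y\in[0,1)^m$, we have
\[
 2^sx'_j={\rm const}+y_j+y_{j-1}+\sum_{k<j-1}T_{jk}y_k+O(2^{-q}).
\]
Up to an error $C$, the entropy of $\cD'^{\,j}_{s+q}$ on this atom is thus the entropy of a function of the discretized vector $y$. In computing its mean we may take the $y_k$ to be independent. Adding an independent variable lowers $H_q$ by at most a constant. Also, each atom of $\cD_s$ meets at most $C$ atoms of $\cD'_s$. Lemma~\ref{l:prod} for the chart $x'$ therefore gives
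\begin{equation}\label{eq:conv}
 \langle H_q(\rho_j*\rho_{j-1})\rangle\le\langle H(\cD'^{\,j}_{s+q}\mid\cD'_s)\rangle+C=q\delta_j+C.
\end{equation}

\smallskip\noindent\textbf{Few components of $\rho_j$ are uniform.}
For $r\ge0$ and $p\ge1$ consider the information function
\[
 \mathcal I(\xi)=-\log_2\nu_Q\big(\cD^j_{s+r+p}(\xi)\,\big|\,(\cD_s\vee\cD^j_{s+r})(\xi)\big).
\]
By Lemma~\ref{l:prod} it has mean $(r+p)\delta_j-r\delta_j=p\delta_j$. By Lemma~\ref{l:piece} at the scale $s+r$, we have $\langle(p\delta_j-\mathcal I)_+\rangle=o(p)$ uniformly in $r$. Hence also $\langle(\mathcal I-p\delta_j)_+\rangle=o(p)$. The entropy $H_p$ of a component of $\rho_j$ of level $r$ is a conditional expectation of $\mathcal I$.

Fix $0<\varepsilon<(1-\delta_j)/2$. By the inequalities of Jensen and Markov, we can fix $p$ such that for every $r$ a component of $\rho_j$ of level $r$ has $H_p>(1-\varepsilon)p$ with mean probability at most $\varepsilon$.

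\smallskip\noindent\textbf{Conclusion.}
Let $c$ be given by Theorem~\ref{t:hoc}, and let $q$ be large. We always have $H_q(\rho_j*\rho_{j-1})\ge H_q(\rho_j)-C$. So \eqref{eq:marg} and \eqref{eq:conv} show that the pair $(\rho_j,\rho_{j-1})$ satisfies the hypothesis of that theorem, except with mean probability at most $2C/(cq)\le\varepsilon$. When it does, let $I$ and $J$ be the resulting sets. By the choice of $p$, the mean of $\#I$ is at most $\varepsilon q/(1-\varepsilon)\le2\varepsilon q$. By \eqref{eq:multi},
\[
 H_q(\rho_{j-1})\le\#I+3\varepsilon q+O(p).
\]
Taking means gives $\delta_{j-1}\le6\varepsilon+O(p/q)$. Let $q\to\infty$ and then $\varepsilon\to0$. This proves \eqref{eq:goal}.
\end{proof}

\section{Proof of Theorem~\ref{thm:A}}\label{s:proof}

In constant curvature $\cA$ is one point, its level set is $T^1M$, and the theorem is trivial. So assume that the curvature is not constant. Let $\cA_0=\{\alpha\colon\cE^*(\alpha)\ge0\}$. This is the compact set of limit points of $\kappa(\gamma)/|\gamma|$.

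\begin{proposition}\label{p:horse}
Let $\alpha=\sum_lw_l\alpha^l$ be a convex combination of points $\alpha^l\in\cA_0$, and suppose that $\alpha$ lies in the relative interior of $\conv\cA_0$. For every $\varepsilon>0$ there is a twisted measure $\mu$ with
\[
 \lambda(\mu)=\alpha\quad\text{and}\quad h(\mu)\ge\sum_lw_l\cE^*(\alpha^l)-\varepsilon.
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By \eqref{eq:hE} we have $\cA\subset\cA_0$. By Proposition~\ref{p:horse}, $\cA$ contains the relative interior of $\conv\cA_0$. Hence $\cA=\cA_0$, and this set is convex.

Let $\widehat\cE$ be the least concave majorant of $\cE^*$ on $\cA$, and let $\alpha$ be in the relative interior. The proposition and \eqref{eq:hE} give
\[
 \widehat\cE(\alpha)\le\sup_{\substack{\mu\text{ twisted}\\ \lambda(\mu)=\alpha}}h(\mu)\le\sup_{\substack{\mu\text{ ergodic}\\ \lambda(\mu)=\alpha}}h(\mu)\le\cE^*(\alpha)\le\widehat\cE(\alpha).
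\]
The common value is at most $\cE(\alpha)$, by the definition of $P$. Conversely, a supporting hyperplane of $\widehat\cE$ at $\alpha$ provides $q$ with $P(q)\le\widehat\cE(\alpha)+q\cdot\alpha$. So the common value is $\cE(\alpha)$.

If $\mu$ is twisted and $\lambda(\mu)=\alpha$, then $\nu^+(L(\alpha))=1$. Propositions~\ref{p:dim} and~\ref{p:upper} now show that the Hausdorff and packing dimensions of $L(\alpha)$ both equal $D(\cE(\alpha),\alpha)$. Finitely many $\Gamma$-translates of any nonempty open set cover $S$, so the same is true of the part of $L(\alpha)$ in any such set. This proves the statements on local stable and unstable manifolds.

Finally, $\cL(\alpha)$ is locally $C^1$ equivalent to a product of two such parts and an interval. Since their Hausdorff and packing dimensions agree, the dimensions of the factors add.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:horse}]
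By adding finitely many points of small total weight, we may assume that all $w_l$ are positive and that the $\alpha^l$ affinely span the affine hull of $\cA_0$.

\smallskip\noindent\textbf{The action on flags.}
Let $\cF$ be the bundle of complete flags $F^0\subset\ldots\subset F^m$ in $TS$. For $z=(\xi,F)\in\cF$, let $e^{-a_j(\gamma,z)}$ be the norm of the map induced by $d\gamma(\xi)$ on $F^{m-j+1}/F^{m-j}$. Then $a=(a_1,\ldots,a_m)$ is an additive cocycle. For a chart $\psi$, let $\Omega(\psi)\subset\cF$ be the open set of flags which, in this chart, are in general position with $\langle e_1\rangle\subset\langle e_1,e_2\rangle\subset\ldots$. By Proposition~\ref{p:zar},
\begin{equation}\label{eq:meets}
 \text{every $\Gamma$-orbit in $\cF$ meets every }\Omega(\psi).
\end{equation}

Flags in general position are the images of $\langle e_m\rangle\subset\langle e_{m-1},e_m\rangle\subset\ldots$ under upper triangular unipotent matrices. The diagonal matrix in \eqref{eq:cartan} multiplies the entry $(i,k)$, $i<k$, of such a matrix by $e^{\kappa_k-\kappa_i}\le1$. Call a sequence with $|\gamma|\to\infty$ \emph{convergent} if $\varphi_\gamma$, $\psi_\gamma$, and all these factors converge, and let $\psi=\lim\psi_\gamma$. Every sequence with $|\gamma|\to\infty$ has a convergent subsequence. Along a convergent sequence, uniformly on compact subsets of $\Omega(\psi)$, the maps $\gamma$ converge to a continuous map and $a(\gamma,\cdot)-\kappa(\gamma)$ stays bounded. If all the factors tend to $0$, the limit map is constant.

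\smallskip\noindent\textbf{Choice of a periodic orbit.}
By Proposition~\ref{p:simple} for the Liouville measure, there is a convergent sequence for which all gaps $\kappa_j-\kappa_{j+1}$ tend to infinity. Let $z$ be its limit. By \eqref{eq:meets}, $\theta z\in\Omega(\psi)$ for some $\theta\in\Gamma$. For $\gamma$ far out in the sequence, $\gamma_0=\theta\gamma$ maps a small closed ball about $\theta z$ into itself. So it fixes a flag $z_0=(\xi_0,F_0)$, and $\chi=a(\gamma_0,z_0)$ satisfies $\chi_1>\ldots>\chi_m>0$.

Let $\eta_0$ be the other fixed point of $\gamma_0$ in $S$. In a suitable chart $\psi_0$ with pole $\eta_0$, the map $\gamma_0$ is a diagonal matrix $\Delta$ with entries $\pm e^{-\chi_j}$. Uniformly on compact subsets of $\Omega(\psi_0)$, we have $\gamma_0^N\to z_0$ and $a(\gamma_0^N,\cdot)=N\chi+O(1)$.

By Proposition~\ref{p:zar} choose $\theta_*\in\Gamma$ such that $d(\psi_0\theta_*\psi_0^{-1})(0)=T^+T^-$, with $T^+$ upper triangular, $T^-$ lower triangular and unipotent, and all $T^-_{j,j-1}\ne0$. In particular $\theta_*z_0\in\Omega(\psi_0)$.

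\smallskip\noindent\textbf{Choice of the alphabet.}
For each $l$ there are times $t^l_k\to\infty$ and nonempty sets $\Gamma^l_k\subset\Gamma$ such that, as $k\to\infty$ and uniformly for $\gamma\in\Gamma^l_k$,
\[
 |\gamma|=t_k^l+O(1),\qquad\kappa(\gamma)=t_k^l(\alpha^l+o(1)),\qquad\log\#\Gamma^l_k\ge t_k^l(\cE^*(\alpha^l)-o(1)).
\]
The data in the definition of convergence range in a compact metric space. By the pigeonhole principle and passing to a subsequence, we may therefore assume that the elements of $\Gamma_k^l$ converge uniformly, with a limit map $\Lambda_l\colon\Omega(\psi^l)\to\cF$. By \eqref{eq:meets} choose $\theta_l,\theta_l'\in\Gamma$ with
\[
 \theta_lz_0\in\Omega(\psi^l),\qquad\theta'_l\Lambda_l(\theta_lz_0)\in\Omega(\psi_0).
\]

Call the elements $\theta_l'\gamma\theta_l$ with $\gamma\in\Gamma_k^l$, together with ${\rm id}$ and $\theta_*$, the \emph{cores}. There are a compact neighborhood $\cU$ of $z_0$ and a compact set $\cK\subset\Omega(\psi_0)$, containing $\cU$ in its interior, such that for large $k$ every core maps $\cU$ into $\cK$. Let $B\subset S$ be the projection of $\cK$, and let $B^-$ be a closed ball about $\eta_0$ disjoint from $B$.

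The alphabet $\Theta_k$ consists of the \emph{letters} $\gamma_0^Nc\gamma_0^N$, one for each core $c$. We fix $N$ large, independently of $k$. Then every letter maps $\cK$ into $\cU$ and $S\setminus B^-$ into $B$. On $\cK$ its cocycle is
\begin{equation}\label{eq:letter}
 a=\kappa(\gamma)+2N\chi+O(1),
\end{equation}
where $O(1)$ does not depend on $N$ or $k$. For the two special cores the term $\kappa(\gamma)$ is omitted. For large $N$, all entries and all gaps of \eqref{eq:letter} are at least $1$. From now on constants may depend on $N$, but not on $k$.

\smallskip\noindent\textbf{The suspension flow.}
For $\omega\in\Theta_k^{\bZ}$, the usual ping-pong argument shows that the limits
\[
 \xi(\omega)=\lim_{r\to\infty}\omega_0\cdots\omega_r\xi_0\in B,\qquad
 \eta(\omega)=\lim_{r\to\infty}\omega_{-1}^{-1}\cdots\omega_{-r}^{-1}\eta_0\in B^-
\]
exist and are continuous. The geodesic joining them passes at bounded distance from $o$. Let $v(\omega)$ be its tangent vector closest to $o$. With $\sigma$ the shift, $\omega_0v(\sigma\omega)=g^{\tau(\omega)}v(\omega)$, where $\tau(\omega)=|\omega_0|+O(1)$ is continuous and, for large $N$, positive. So the suspension of $\sigma$ under $\tau$ maps equivariantly into the geodesic flow.

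Up to bounded identifications, the unstable derivative along the first $r$ letters is the inverse of $d(\omega_0\cdots\omega_{r-1})$ at $\xi(\sigma^r\omega)$. The fiber of $\cK$ over this point contains a ball of fixed size. Such a ball contains a flag $z$ uniformly in general position with respect to the singular directions of this derivative. The logarithms of the singular values of the unstable derivative are therefore
\begin{equation}\label{eq:sv}
 a(\omega_0\cdots\omega_{r-1},z)+O(1),
\end{equation}
and the first term is a sum of $r$ terms of the form \eqref{eq:letter}. In particular, the ratios of consecutive singular values grow uniformly exponentially. By the criterion of Bochi and Gourmelon \cite{BoG}, $E^\u$ then has a continuous dominated splitting into lines over $\Theta_k^\bZ$.

Let $\mathbf p$ be a positive probability vector on $\Theta_k$, and let $\mu_{\mathbf p}$ be the image in $T^1M$ of the suspended Bernoulli measure. It is ergodic with simple spectrum. Its exponents are quotients of integrals of continuous functions, so they depend continuously on $\mathbf p$.

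\smallskip\noindent\textbf{The measures $\mu_{\mathbf p}$ are twisted.}
Let $\nu^-$ and $\nu^+$ be the laws of $\eta(\omega)$ and $\xi(\omega)$. These variables are independent, so $\nu^-\times\nu^+\times{\rm Leb}$ is absolutely continuous with respect to $\widetilde\mu_{\mathbf p}$.

Consider the constant sequence $\gamma_0^{2N}$, and the sequence which differs from it only by $\omega_{-1}=\gamma_0^N\theta_*\gamma_0^N$. Both have the future $\xi_0$. Their fast flags are the standard flags of the charts $\psi_0$ and $\psi_0\circ\omega_{-1}$. The derivative of the transition between these charts at the origin is $\Delta^NT^+T^-\Delta^N$. Its lower triangular factor $\Delta^{-N}T^-\Delta^N$ has nonzero subdiagonal entries. Since the splitting is continuous and the Bernoulli measure has full support, twisted triples have positive $\nu^-\times\nu^-\times\nu^+$-measure. By Fubini's theorem, $\mu_{\mathbf p}$ is twisted.

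\smallskip\noindent\textbf{Choice of the weights.}
Let $w'$ be a probability vector near $w$. Give each of the two special letters the probability $1/k$. Divide the rest among the classes $\Gamma^l_k$ in proportion to $w'_l/t_k^l$, uniformly within each class. Call the resulting vector $\mathbf p$. By \eqref{eq:letter} and \eqref{eq:sv},
\begin{equation}\label{eq:exps}
 \lambda(\mu_{\mathbf p})=\sum_lw_l'\alpha^l+o(1)\quad\text{as }k\to\infty,\text{ uniformly in }w'.
\end{equation}

The points $\omega_0\cdots\omega_io$ stay at bounded distance from the geodesic of $\omega$, and the class of a letter determines its length up to a constant. So given the geodesic and the preceding points, there are at most $C$ possibilities for the next letter. Passing from the suspension to $\mu_{\mathbf p}$ thus loses at most $\log C$ of entropy per letter. By Abramov's formula,
\[
 h(\mu_{\mathbf p})\ge\frac{-\sum\mathbf p\log\mathbf p-\log C}{\int\tau\,d\mathbf p^{\bZ}}\ge\sum_lw'_l\cE^*(\alpha^l)-o(1).
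\]

The affine map $w'\mapsto\sum_lw'_l\alpha^l$ is onto the affine hull of $\cA_0$. Restrict $w'$ to a small ball about $w$ in an affine subspace on which this map is an isomorphism. The continuous map $w'\mapsto\lambda(\mu_{\mathbf p})$ takes values in the same affine hull, by \eqref{eq:hE}. By \eqref{eq:exps} and Brouwer's theorem, it takes the value $\alpha$ once $k$ is large. If the ball is small enough and $k$ is large enough, the corresponding measure has the required entropy.
\end{proof}

\end{document}
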